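# Finitely presented simple groups of arbitrarily large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d$ we construct a finitely presented simple group that cannot be generated by $d$ elements. In particular, not every finitely presented simple group is 2-generated. The group can be chosen to contain any given finitely generated group with solvable word problem.

## 1. Introduction

Every finite simple group is 2-generated [AG]. Guba [Gu] constructed a finitely generated simple group that is not, and Osin and Thom [OT] constructed simple groups of every rank $n\ge2$. These constructions impose infinitely many relations.

Whether a *finitely presented* simple group can fail to be 2-generated is a well-known open question. It is Question 6.1, and a stated motivation, of Bleak, Elliott and Hyde [BEH]. They excluded many candidates by proving that every finitely generated simple vigorous group of homeomorphisms of the Cantor set is 2-generated. Bleak, Donoven, Harper and Hyde [BDHH] showed that these groups are even $(2,3)$-generated and $\frac32$-generated. The simple groups in the recent proof of the Boone–Higman conjecture [OA] are twisted Brin–Thompson groups [BZ], so they too are vigorous and 2-generated. To my knowledge, no finitely presented simple group was known to need three generators.

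**Theorem A.** *Let $d\ge1$, and let $\Gamma$ be a finitely generated group with solvable word problem. There is a finitely presented simple group $G$ that contains $\Gamma$ and cannot be generated by $d$ elements. In fact $G$ acts edge-transitively on a tree, and is not generated by an edge stabiliser together with $d$ further elements.*

Following [BEH], a group of homeomorphisms of the Cantor set is *flexible* if it can move any proper clopen set into any nonempty one. An element has *small support* if it fixes a nonempty clopen set pointwise. The next statement shows that these conditions cannot replace vigour in the theorem of [BEH].

**Corollary B.** *The groups $G$ are flexible groups of homeomorphisms of the Cantor set, generated by elements of small support.*

**Method.** The group $G$ acts on a tree with a prescribed local action, as in [BM, Sm], and is simple by the argument of Tits [Ti]. The local action is that of a small cancellation group. This allows us to bound the rank from below using Stallings folds [St] and the graph move of Arzhantseva and Olshanskii [AO] (Section 4).

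The main difficulty is finite presentation (Section 3). It requires a finitely presented group $P$ containing a certain extension of itself, which we build in Sections 5–7. The principle used there is bounded self-reference: Kleene's recursion theorem is applied to an algorithm that calls itself only on shorter words. This principle is used for monoids in [OA]. We implement it for groups, using Higman's rope trick [Hi], a version of the Rips construction [Ri], and an embedding theorem of Olshanskii [Ol]. No result of [OA] is used.

Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$.

## 2. The input

Let $V$ be Thompson's finitely presented simple group. For a nonempty clopen set $X$, let $V(X)\cong V$ be the subgroup supported on $X$. Partition the Cantor set into cones $X_0,\dots,X_6$, and regard permutations of $\{0,\dots,6\}$ as elements of $V$. Put
$$U=X_0\cup X_1\cup X_2\cup X_3,\qquad c=(1\,2\,3),\qquad \sigma=(4\,5),$$
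$$D=V(U)\times\langle\sigma\rangle,\qquad E=V(X_0\cup X_3)\times\langle(1\,2)\sigma\rangle .$$
Choose $\xi\in V$ mapping $U$, $X_4$, $X_6$ onto $X_0$, $X_1\cup X_4$, $X_3\cup X_6$ respectively, and defined on $X_5$ so that $\xi\sigma\xi^{-1}=(1\,2)\sigma$.

When new generators are adjoined to a group we call them *stable letters*, and we call the subwords between them *coefficients*. A *corner* consists of two consecutive stable letters and the coefficient between them. A *segment* of a relator $r$ is a subword of a cyclic permutation of $r^{\pm1}$ that begins and ends with a stable letter.

**Proposition 2.1.** *Given $d$ and $\Gamma$, there are finitely presented groups $V\le P\le L\le B$, with $\Gamma\le P$, that have the following properties.*

**(A)** *$L$ is obtained from $P$ by adding $m>d$ stable letters $t_i$ and finitely many relators. Each relator has at least $30d+100$ stable letters, with pairwise distinct indices. If a word involving a stable letter represents an element of $P$, then it contains either a* pinch *$t_i^{\mp1}\,1\,t_i^{\pm1}$ or a segment with all but at most $9$ of the stable letters of a relator. Here coefficients are compared in $P$.*

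*Moreover $L=N\rtimes P$, where $N=\langle t_i\rangle$ is infinite, and $P$ is malnormal in $L$ and normally generates it.*

**(B)** *$B$ contains the groups*
$$B_0=\langle L,u\mid [u,P]=1\rangle\ \le\ B_1=\langle B_0,z\mid [z,D]=1\rangle .$$
*Write $B_0=W\rtimes L$, where $W$ is free on the elements $xux^{-1}$, $x\in N$. Let $W_0\le W$ be the kernel of the exponent sum of the basis element $u$. Put*
$$Q=W_0P,\qquad B^+=\langle B,h\mid h^2=1,\ [h,Q]=1\rangle .$$
*There is an embedding $\gamma:B^+\to P$, equal to the identity on $V$, such that $\gamma([u,h])$ normally generates $P$.*

**(C)** *There are $t_B\in B$ and $t_P\in P$ centralising $E$ such that $B\times P$ is generated by the diagonal copy of $V$ and $(t_Bct_B^{-1},\,t_Pct_P^{-1})$.*

**(D)** *If $n\ge1$, $y_0,\dots,y_n\in\gamma(B^+)$ and $y_1,\dots,y_{n-1}\notin V$, then, for all choices of signs,*
$$y_0\,(t_Pc^{\pm1}t_P^{-1})\,y_1\cdots(t_Pc^{\pm1}t_P^{-1})\,y_n\ne1 .$$

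We first deduce Theorem A from this proposition.

## 3. The simple group

### 3.1 A recursion

Identify $L/P$ with $N$, so that $np\in L$ acts by $x\mapsto npxp^{-1}$. This action is faithful, and $P$ acts freely on $N\setminus\{1\}$. Let
$$A^+=\langle P,a,h\mid a^3=h^2=1,\ [h,P]=[a,V(U)]=1,\ \sigma a\sigma=a^{-1}\rangle=A\rtimes P .$$
Here $A$ is the free product of $\langle h\rangle$ and the groups $\langle pap^{-1}\rangle$, $pD\in P/D$.

For $\ell\in L$ write $\ell'=(\ell,\ell)$ and $\hat\ell=(1,\ell)$ in $B\times L$, and identify $B$ with $B\times1$. Let the diagonal $L'$ act on $A$ through the retraction $L\to P$. Define
$$H=(B\times L)*_{L'}(A\rtimes L')=K\rtimes\hat L,\qquad K=B*A,$$
$$S=K\rtimes\hat P=(B\times P)*_{P'}A^+ .$$
The group $S$ is finitely presented. So is $H$, because $N$ is finitely generated. Let $H^0$ and $S^0$ be the index-two subgroups in which $h$ has even exponent sum.

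Put $\bar t=(t_B,t_P)$ and $\mu=(\gamma(z)\xi^{-1})'\,\bar t\in B\times P$. Define $\pi:B*_PA^+\to S$ by
$$\pi(b)=\gamma(b)'\quad(b\in B),\qquad \pi(h)=h\,\gamma(h)',\qquad \pi(a)=\mu\,(ac')\,\mu^{-1}.$$
The relations involving $h$ are respected, because $h$ centralises $P'$ and $\gamma(h)$ centralises $\gamma(P)$. For $v\in D$ we have $\mu^{-1}v'\mu=(\xi v\xi^{-1})'$, since $\xi D\xi^{-1}\le E$. The element $ac'$ has order three, is centralised by $V(X_0)'$, and is inverted by $((1\,2)\sigma)'$. So the relations involving $a$ are respected too.

Put $\delta=[u,h]$.

**Lemma 3.1.** *The map $\pi$ is onto. The normal closure of $\pi(\delta)$ in $S$ is $S^0$, and $S^0$ is perfect.*

*Proof.* The image contains $\gamma(B)'\supseteq V'$. It therefore contains the $\bar t$-conjugates of $ac'$ and of $(0\,3)'$. Conjugating $(0\,3)'$ by powers of $ac'$ gives $(0\,1)'$ and $(0\,2)'$. Hence the image contains $\bar tc'\bar t^{-1}$. By (C) it contains $B\times P$, and then also $a$ and $h$.

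We have $\pi(\delta)=\gamma([u,h])'$. By (B), its normal closure contains $V'$. The normal closure of $V'$ contains $V\times V$, hence $B\times P$ by (C), and hence $a$, which is inverted by $\sigma'$. So both normal closures equal $S^0$. As $V$ is perfect, so is $S^0$. ∎

Define $\Psi:H\to S^N\rtimes L$, the unrestricted wreath product, as follows. It sends $\hat\ell$ to $\ell$, sends $b\in B$ to the constant function $\pi(b)$, and sends $\alpha\in A$ to the function $x\mapsto\pi(x\alpha x^{-1})$. This respects the action of $L'$ on $A$: if $\ell=np$ moves the point $x_0$ to $x$, then $\ell x_0=xp$ in $L$.

Write $\pi_x(g)$ for the $x$-coordinate of $\Psi(g)$. Each $\pi_x$ is a homomorphism on $K$, and $\pi_1$ is a homomorphism on $S$. All of them preserve the parity of $h$. Since $x^{-1}ux\in Q$ for $x\neq1$,
$$\pi_x(\delta)=1\qquad(x\ne1).\tag{1}$$

Let $T_0$ be the rooted tree of finite words over $N\setminus\{1\}$, and let $T=T_0\cup1T_0$ be the tree in which the first letter may also be $1$. The recursion
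$$g(xw)=(gx)\ \pi_{gx}(g)(w)$$
defines an action of $S$ on $T_0$, and then an action of $H$ on $T$. Let $\varepsilon_0$ be the edge from the empty word to the word $1$. Its stabiliser in $H$ is $S$. Let $s$ be the automorphism of $T$ that exchanges $w$ and $1w$ for all $w\in T_0$.

Let $G^+\le\operatorname{Aut}(T)$ be generated by $s$ and the image of $H^0$. **The group $G$ is the index-two subgroup of $G^+$ that preserves the bipartition of $T$.** It contains $\hat L$, and hence $\Gamma$.

### 3.2 Detection and contraction

Let $H_\infty=H/\langle\!\langle\delta\rangle\!\rangle$, and let $K_\infty$ and $S_\infty$ be the images of $K$ and $S$. Since $\ell'\delta\ell'^{-1}=[\ell u\ell^{-1},h]$, the effect of this quotient is to make $h$ commute with $W$.

**Lemma 3.2.** *If $k\in K$ is nontrivial in $K_\infty$, then for all but finitely many $x$ the element $\pi_x(k)$ is nontrivial in $S/K=P$.*

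*Proof.* The group $K_\infty$ is the free product of $Z=B*_W(W\times\langle h\rangle)$ and the groups $\langle pap^{-1}\rangle$. By (1), multiplying $k$ by a conjugate of $\delta^{\pm1}$ changes only one coordinate. So we may assume that
$$k=k_0\,(p_1a^{\pm1}p_1^{-1})\,k_1\cdots(p_na^{\pm1}p_n^{-1})\,k_n$$
is a normal form, with each $k_i$ a reduced word for the amalgam $Z$.

Let $k_i(x)\in B^+$ result from replacing $h$ by $xhx^{-1}$ in $k_i$. If $b\in B\setminus W$, then $x^{-1}bx\in WP$ for at most one $x$, by malnormality. So if $k_i\notin B$, then $k_i(x)\notin B$ for almost all $x$. When $n=0$, the image of $\pi_x(k)$ in $P$ is $\gamma(k_0(x))$, and we are done.

When $n\ge1$, the image has the form in (D). It suffices to show that, for $0<i<n$ and almost all $x$,
$$z^{-1}p_i^{-1}\,x^{-1}k_i(x)x\,p_{i+1}z\notin V .$$
This is clear if $k_i\notin B$. If $k_i=1$, then $p_i^{-1}p_{i+1}\notin D$, and Britton's lemma applies.

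If $k_i\in B\setminus\{1\}$, failure would give $k_i\in x\langle P,u,z\rangle x^{-1}$. In $B_1=L*_P\langle P,u,z\rangle$, the intersection of these subgroups for $x_1\ne x_2$ is $x_1Px_1^{-1}\cap x_2Px_2^{-1}=1$. So failure occurs for at most one $x$. ∎

For $g\in S$, let $\lambda(g)$ be the least number of letters $a^{\pm1},h$ in a word for $g$ over $(B\times P)\cup\{a^{\pm1},h\}$.

**Lemma 3.3.** *If $g\in S\setminus\{1\}$ is trivial in $S_\infty$, then $\lambda(\pi_x(g))<\lambda(g)$ for every $x$.*

*Proof.* The group $S_\infty$ is obtained from $B\times P$ by amalgamating $\langle a\rangle\rtimes D'$ along $D'$, and $\langle h\rangle\times WP'$ along $WP'$. A word realising $\lambda(g)$ has no subword $a^{\pm1}va^{\pm1}$ with $v\in D'$. Being trivial in $S_\infty$, it must therefore have a subword $hwp'h=hwhp'$ with $w\in W$ and $p\in P$.

Every coordinate of $hwh$ is an element of $\langle h\rangle\times P'$ of even parity, so it lies in $P'$. Coordinates of elements of $B\times P$ also lie in $P'$. Each remaining letter $a^{\pm1}$ or $h$ contributes at most one such letter to each coordinate. ∎

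### 3.3 Finite presentation

Let $\Delta$ be the normal closure of $\delta$ in $K$. It is normal in $S=KP'$, since $P'$ centralises $\delta$. By Lemma 3.1, $\pi_1(\Delta)=S^0$.

The group $\Delta_0=\Delta\cap\ker\pi_1$ is finitely normally generated in $S$. To see this, take a finite subset $X\subset\Delta$ that contains $\delta$ and maps onto a generating set of $S^0$. Impose on $X$ a finite set of defining relators of $S^0$. Also equate the conjugate of each element of $X$ by each generator of $S$, or its inverse, with a word in $X$ having the same $\pi_1$-image. These finitely many relators lie in $\Delta_0$. Modulo them, $\Delta$ is generated by $X$ and $\pi_1$ is injective on it.

Thus $\tilde H=H/\langle\!\langle\Delta_0\rangle\!\rangle$ is finitely presented, and so is the image $\tilde H^0$ of $H^0$. By (1), $\Psi$ factors through $\tilde H$. Let $j_1:S^0\to\tilde H^0$ be the inverse of $\pi_1$ on the image of $\Delta$, and put $j_x(g)=\hat xj_1(g)\hat x^{-1}$.

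The element $j_x(g)$ has coordinate $g$ at $x$, and trivial coordinates elsewhere. The groups $j_x(S^0)$ are normal in the image of $K$ and intersect pairwise trivially, so they commute. They generate $\ker(\tilde H\to H_\infty)$. Hence every $g$ in this kernel is a finite product
$$g=\prod_x j_x(\pi_xg).\tag{2}$$

Define
$$\tilde G=\big\langle\,\tilde H^0,\ s\ \big|\ s^2=1,\quad s\,j_1(g)\,s=g\,j_1(\pi_1g)^{-1}\ \ (g\in S^0)\,\big\rangle .\tag{3}$$
The element $g\,j_1(\pi_1g)^{-1}$ centralises $j_1(S^0)$, so both sides of the last relation are multiplicative in $g$. Therefore $\tilde G$ is finitely presented. Both sides act as $g$ on $T_0$ and trivially on $1T_0$. So $\tilde G$ maps onto $G^+$.

**Proposition 3.4.** *The map $\tilde G\to G^+$ is an isomorphism.*

*Proof.* We first show, by induction on $\lambda(g)$, that if $g\in S^0$ acts trivially on $T_0$, then $j_1(g)=1$ in $\tilde G$. Assume $g\ne1$. We have $g\in K$, and $\pi_x(g)$ acts trivially on $T_0$ for all $x\neq1$. By Lemma 3.2, $g$ is trivial in $K_\infty$. Now (2) and (3) give
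$$s\,j_1(g)\,s=\prod_{x\ne1}j_x(\pi_xg).$$
Every factor is trivial, by Lemma 3.3 and induction.

If $g\in H^0$ acts trivially on $T$, then Lemma 3.2, formula (2) and the previous paragraph show that $g=1$ in $\tilde G$. So the image $\bar H$ of $H^0$ in $\tilde G$ acts faithfully on $T$.

By (3), the image $\bar S$ of $S^0$ is generated by $j_1(S^0)$ and $sj_1(S^0)s$, so $s$ normalises it. Hence $\tilde G$ is a quotient of $\bar H*_{\bar S}(\bar S\rtimes\langle s\rangle)$. The Bass–Serre tree of this amalgam maps to the barycentric subdivision of $T$. This map is locally bijective, because $\bar H/\bar S=N$, so it is an isomorphism. The kernel of the action of the amalgam on $T$ therefore lies in $\bar H$, and is trivial. ∎

Thus $G$ is finitely presented. The proof also shows that $G$ is edge-transitive, with vertex stabilisers $\bar H$ and $s\bar Hs$ and edge stabiliser $\bar S$.

### 3.4 Simplicity

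To each half-tree $Y$ of $T$ corresponds a $G^+$-conjugate $R_Y$ of $j_1(S^0)$, supported on $Y$. It is perfect by Lemma 3.1. The groups $R_Y$ generate a normal subgroup of $G^+$. This subgroup contains $\bar S\supseteq\hat P$, hence $\hat L$ by (A), and hence $\bar H$. So it is $G$.

Let $M\ne1$ be normal in $G$. A nontrivial $g\in M$ moves some half-tree off itself. That half-tree contains half-trees $Y$ from both $G$-orbits. For such $Y$ and $r_1,r_2\in R_Y$, we have $[r_1,r_2]=[[r_1,g],r_2]\in M$. So $M$ contains every $R_Y$, and $G$ is simple.

*Proof of Corollary B.* The sets of ends of half-trees generate a countable atomless Boolean algebra, and $G$ acts faithfully on its Stone space, a Cantor set. Each nonempty clopen set contains half-tree sets from both orbits. Taking complements, each proper clopen set lies in a half-tree set. This gives flexibility. Elements of the groups $R_Y$ have small support. ∎

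## 4. The lower bound on the rank

Colour the vertices of $T$ by the bipartition. The action of $G^+$ identifies the edges at each vertex with $L/P$, uniquely up to $L$. Two edges $xP,yP$ at a vertex therefore have a $G$-invariant *relative position* $Px^{-1}yP$.

Suppose that $G=\langle\bar S,g_1,\dots,g_d\rangle$. For each $g_j\notin\bar S$, follow the geodesic from $\varepsilon_0$ to $g_j\varepsilon_0$. At each vertex passed, record its colour and the relative position of the two edges used. Call this list an *itinerary*. Its colours alternate, and its double cosets differ from $P$.

A *labelled graph* is a finite connected graph $\Theta$ with a base vertex $o$ and a set of *open* vertices containing $o$. Each edge has a colour. Each oriented edge has a label $pt_i^{\pm1}q$ with $p,q\in P$, and its reverse has the inverse label. A *route* is a path of one colour, with an element of $P$ inserted at each visit to an open vertex. It spells a word, and so has a *value* in $L$.

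A *model* is a labelled graph together with a closed path at $o$ for each itinerary. This path is divided at open vertices into routes whose colours and values follow the itinerary. Call $o$ and the division points *junctions*. Every junction other than $o$ meets edges of both colours. The *cost* of the model is $b+e$, where $b$ is the first Betti number of $\Theta$ and $e$ is the number of open vertices that are not junctions.

A wedge of at most $d$ circles gives a model of cost at most $d$. Among all models of cost at most $d$, choose one with the fewest edges. Every vertex of degree one is then open, since otherwise it could be deleted.

**Step 1. Every pinch in a route is a backtrack.** Otherwise there are distinct edges $\alpha,\beta$ of the same colour, leaving a common vertex, and a route $\alpha^{-1}p\beta$ with value $q\in P$.

If $\alpha$ and $\beta$ end at the same vertex, declare that vertex open, delete $\beta$, and replace it in all routes by $p^{-1}\alpha q$. Then $b$ drops by one and $e$ grows by at most one.

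If they end at different vertices, let $v$ be the end of $\beta$. Multiply the labels entering $v$ by $q^{-1}$ on the right and the labels leaving $v$ by $q$ on the left, and conjugate the insertions at $v$ accordingly. This preserves the double cosets of all values, and reduces us to the case $q=1$. Now identify the two ends, making the result open if either was, and replace $\beta$ by $p^{-1}\alpha$. The cost does not increase.

In both cases we lose an edge, contradicting minimality.

**Step 2. No route spells a segment with all but $10$ stable letters of a relator.** Call a vertex *special* if it is $o$, or an open non-junction, or has degree at least three. There are at most $e+1$ vertices of degree one, so
$$\sum_{\deg v\ge3}(\deg v-2)\le2b+e-1 .$$
The degrees of the special vertices therefore sum to at most $3(2b+e-1)+2(e+1)<6d$.

Suppose that such a route exists. Its edges are distinct, because their indices are, so it passes through special vertices at most $3d$ times. It has more than $10(3d+1)$ edges. Hence it can be written $\beta_1\alpha\beta_2$, where $\alpha$ has more than $10$ edges and no special interior vertex. The interior vertices of $\alpha$ have degree two and meet only one colour, so they are not open.

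The value of $\beta_1\alpha\beta_2$ is represented by a word with $10$ stable letters. Attach a new path $\omega$ of $10$ edges with the same endpoints, colour and value, and delete the edges and interior vertices of $\alpha$. In the routes of the model, remove backtracking inside $\alpha$ and replace $\alpha$ by $\beta_1^{-1}\omega\beta_2^{-1}$. The result is a model of the same cost with fewer edges, a contradiction.

**Step 3. Short values come from short routes.** By Steps 1 and 2 and (A), a route without backtracking whose value lies in $P$ is empty.

If its value is $pt_iq$ with $p,q\in P$, append $q^{-1}t_i^{-1}$ to its word and apply (A). By Step 2 there must be a pinch, and by Step 1 it is at the end. Removing the last edge of the route then leaves a value in $P$. So the route is a single edge with index $i$.

**Step 4. Conclusion.** Consider pairs $(\varepsilon,v)$, where $\varepsilon$ is an edge of $T$ and $v$ is an open vertex of $\Theta$. Allow a *move* from $(\varepsilon_1,v_1)$ to $(\varepsilon_2,v_2)$, at a common vertex of $\varepsilon_1$ and $\varepsilon_2$, if some route from $v_1$ to $v_2$ has the colour of that vertex and has value in the relative position of $(\varepsilon_1,\varepsilon_2)$.

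Moves generate a $G$-invariant equivalence relation $\sim$. So $\{g:(\varepsilon_0,o)\sim(g\varepsilon_0,o)\}$ is a subgroup. It contains $\bar S$ and every $g_j$, and hence equals $G$.

Take a shortest chain of moves from $(\varepsilon_0,o)$ to $(\hat t_i\varepsilon_0,o)$. By Step 3, a move with $\varepsilon_1=\varepsilon_2$ has $v_1=v_2$, and could be omitted. Two consecutive moves at the same vertex of $T$ could be merged, by inserting a suitable element of $P$ between their routes. So the chain follows a geodesic of $T$, and consists of one move.

By Step 3, $\Theta$ has a loop at $o$ with index $i$. This holds for all $i$, so $b\ge m>d$, a contradiction. This proves Theorem A, given Proposition 2.1. ∎

## 5. Encoding programs in a group

We now prove Proposition 2.1. Let $\mathrm{Ack}$ be an increasing computable function with $\mathrm{Ack}(n)\ge 2^n$ that eventually dominates every primitive recursive function. Choose a function $f$ such that:

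- $f(n+1)\ge\mathrm{Ack}(f(n))$;
- $f(n)$ is computable in time polynomial in $f(n)$;
- the word problem of $\Gamma$ is solvable in time $f(n)$.

The running time of a suitable program has these properties. Call a problem *$f$-solvable* if it is solvable in time $f(Cn+C)$ for some constant $C$. This notion absorbs exponential overheads.

We use the following theorem [Ol, Theorem 1.2].

> If the word problem of a finitely generated group is solved by a deterministic Turing machine in space $s(n)$, then the group embeds in a finitely presented group whose space function is at most $Cs(Cn)+Cn$.

The space function bounds the total length of the words stored while a trivial word of length $n$ is reduced to the empty word by elementary transformations. By exhaustive search, it follows that every finitely generated group with $f$-solvable word problem embeds in a finitely presented group with $f$-solvable word problem.

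**Lemma 5.1.** *This embedding can be chosen undistorted.*

*Proof.* Let $M$ be the given group. Code pairs (program, data) by positive words $w$ in the free group $F_2$, with length linear in that of the data. For $g\in M$ and $w\in F_2$, put $\chi(g,w)=1$ if $w$ is a code whose program, on input $w$, outputs $0$ within $f(|g|_M)$ steps. Otherwise put $\chi(g,w)=0$.

Consider the group of nilpotency class at most two generated by involutions $a_q,b_q$ ($q\in M\times F_2$) and a central involution $\zeta$, with $[a_q,b_r]=\zeta^{\chi(q^{-1}r)}$ and all other pairs of generators commuting. Its semidirect product with $M\times F_2$ is finitely generated and has $f$-solvable word problem. Embed this product in a finitely presented group $J$ as above.

Let $v$ be a word of length $n$ in the generators of $J$ that represents $g\in M$. There is a fixed program that reads $v$ from the data part of a code $w$ and computes $\chi(g,w)$, by testing one commutator in $J$. Let $w$ be the code of this program with data $v$. It has length $O(n)$, so the computation takes time at most $f(Cn+C)$.

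If $|g|_M\ge Cn+C$, then $\chi(g,w)=1$ if and only if $\chi(g,w)=0$. Hence $|g|_M<Cn+C$. ∎

Let $\Sigma$ consist of a finite generating set of $V$ and three letters $\mathbf t,\mathbf u,\mathbf h$. For $e\ge1$, let $R_e$ be the set of reduced $\Sigma$-words $w$ that program number $e$ accepts within $f(\operatorname{length}(w)+e)$ steps.

Let $F^{(0)}$ be free on $\Sigma$, a copy $\tilde\Sigma$ of $\Sigma$, and a letter $\alpha$. Put $F=F^{(0)}*\langle\beta\rangle$ and $F^{(e)}=\beta^eF^{(0)}\beta^{-e}$, and define
$$Z_e=\langle\beta^e\,w\alpha\tilde w^{-1}\beta^{-e}:w\in R_e\rangle,\qquad Z=\langle Z_e:e\ge1\rangle,$$
$$M=F*_Z\bar F,\qquad M_e=F^{(e)}*_{Z_e}\bar F^{(e)}\le M .$$
Here bars denote second copies. An *$M_e$-word* is a word in the natural bases of $F^{(e)}$ and $\bar F^{(e)}$.

In a reduced product of the generators $w\alpha\tilde w^{-1}$, no letter $\alpha$ cancels. The word $w$ belonging to a given $\alpha^{\pm1}$ is recovered from the prefix before it by deleting the letters $\alpha^{\pm1}$, removing tildes and reducing. Hence:

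$(*)$ *An element of $Z_e$ of length $n$ in $F^{(e)}$ is a product of generators and their inverses with $\operatorname{length}(w)\le n$, and all partial products have length at most $2n$.*

It also follows that membership in $Z$, and therefore the word problem of $M$, is $f$-solvable.

An element of $M_e$ of length $n$ in $M$ has a reduced form for the amalgam of total length at most $n$. Its syllables lie in $ZF^{(e)}Z$ or in the second copy of this set. Applying the retraction of $*_iF^{(i)}$ onto $F^{(e)}$ to each syllable gives an $M_e$-word of length at most $n$ for the same element.

Apply Lemma 5.1 to $M\times\Gamma$. We obtain a finitely presented group $J\ge M\times\Gamma$ with $f$-solvable word problem and the following property.

$(**)$ *Every element of $M_e$ of length $n$ in $J$ is represented by an $M_e$-word of length at most $Cn$, where $C$ is independent of $e$.*

For an $M_e$-word $w$, let $\varphi(w)$ be the $\Sigma$-word obtained by keeping the unbarred basis letters that correspond to $\Sigma$ and deleting all others.

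## 6. Local word problems

We will run the usual algorithms for HNN extensions and small cancellation quotients over a "word problem" that is not yet known to define a group. This section shows that each algorithm shrinks the range of validity by only a constant factor.

An *alphabet* consists of the generators of $V$, of weight $0$, and finitely many letters of positive weight. In this section and the next, $|w|$ is the total weight of a word $w$. An *evaluator* is a function $\rho$ from words to $V\cup\{\bot\}$ that sends each word of weight $0$ to its value. The symbol $\bot$ stands for "not in $V$".

Call $\rho$ *$k$-consistent* if, for all words $w,w_1,w_2$ of weight at most $k$,
$$\rho(ww^{-1})=1,\qquad\text{and}\qquad \rho(w)=v\in V\ \Longrightarrow\ \rho(w_1ww_2)=\rho(w_1vw_2).$$
Write $w\equiv y$ if $\rho(wy^{-1})=1$. Call a word *short* if its weight is at most $k/C$. Here and below $C$ denotes a sufficiently large constant, depending only on the constants in the hypotheses.

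Let $\rho$ be $k$-consistent. For short words, $w\equiv y$ implies
$$\rho(w_1ww_2)=\rho(w_1wy^{-1}yw_2)=\rho(w_1yw_2).$$
So on short words $\equiv$ is an equivalence relation compatible with products and inverses, and $\rho(w)=v$ exactly when $w\equiv v$. Any group calculation is thus valid, however many steps it has, provided all its words are short. If $\rho$ is $k$-consistent for every $k$, it defines a group containing $V$.

A *local subgroup* is a set of words that contains the empty word and, on short words, is $\equiv$-invariant and closed under products and inverses.

Now enlarge the alphabet. A *reduction* is a function $\kappa$ from new words to old words or $\bot$ that fixes old words and satisfies $|\kappa(w)|\le C|w|$. It is *good* if, for short words,
$$\kappa(ww^{-1})\equiv1,\qquad\text{and}\qquad\kappa(w)\equiv y\ \Longrightarrow\ \kappa(w_1ww_2)\equiv\kappa(w_1yw_2).$$
Here $y$ is an old word, and $\bot\equiv\bot$. If $\kappa$ is good, then $\rho\kappa$ is a $(k/C)$-consistent evaluator, and $\{w:\kappa(w)\ne\bot\}$ is a local subgroup for it.

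### 6.1 HNN extensions

Let $\theta_1,\theta_{-1}$ be maps defined on two local subgroups, inducing mutually inverse multiplicative maps on classes of short words. Adjoin a stable letter $t$. A *pinch* replaces $t^{-\epsilon}yt^{\epsilon}$ by $\theta_\epsilon(y)$, when this is defined. To compute $\kappa(w)$, perform pinches, leftmost first, for as long as possible. Return $\bot$ if a stable letter remains.

**Lemma 6.1.** *If no sequence of pinches multiplies the weight of a word by more than a fixed constant, then $\kappa$ is good. The same holds for a stable letter $t=t^{-1}$ with $\theta_{\pm1}$ the identity.*

*Proof.* All words below have weight at most a constant times that of the words we start with, so they are short.

Replacing coefficients by equivalent ones changes neither the available sequences of pinches nor the class of a final old word. The same holds for a *slide* $yt^\epsilon\leftrightarrow t^\epsilon\theta_\epsilon(y)$. Indeed, the two words continue to differ by that slide until this occurrence of $t$ is pinched, and then they have equivalent coefficients.

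Two disjoint pinches commute. Two overlapping pinches, in $t^{-\epsilon}y_1t^\epsilon y_2t^{-\epsilon}$, give $\theta_\epsilon(y_1)y_2t^{-\epsilon}$ and $t^{-\epsilon}y_1\theta_{-\epsilon}(y_2)$, which differ by a slide. By induction on the number of stable letters, if one sequence of pinches removes them all, then every maximal sequence does, with an equivalent result.

Goodness follows by pinching $ww^{-1}$ from the middle, and by pinching $w_1ww_2$ inside $w$ first. ∎

### 6.2 Small cancellation

We need two families of relators.

**Type I.** Put $E_*=1$ and $n=30d+100$. For each old letter or inverse letter $p$, and each $1\le j\le n$, choose a power of two $a_{p,j}$, all of them distinct. Take $m>4\max a_{p,j}$ and stable letters $t_i$, $i\in\mathbb Z/m$. Fix one old letter $p_0$. The relators, for all $p$ and $i$, are
$$p\,t_i^{-1}p^{-1}\,t_{i+a_{p,1}}\cdots t_{i+a_{p,n}},\qquad\quad t_{i+a_{p_0,1}}\sigma\cdots t_{i+a_{p_0,n}}\sigma .$$

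**Type II.** Put $E_*=E$, and take $n\ge50$ and one stable letter $t$. List the old letters of positive weight, together with two extra entries $g_1=1$ and $g_2\in\{1,\sigma\}$. For each entry $g$ take a relator
$$t\,g\,w_g(t),\qquad\text{where}\quad w_g(t)=\prod_{j=1}^n tct^{-1}v_{g,j}.$$
We may also include a relator $\prod_{j=1}^n t\boldsymbol\delta t^{-1}v_{j}$, where $\boldsymbol\delta$ is an old word with $\rho(\boldsymbol\delta)=\bot$.

Each $v$ here is an element of $V$ of order three. It cyclically permutes $X=X_0\cup\dots\cup X_5$ and two cones inside $X_6$, and fixes everything else. All these cones are pairwise disjoint. Since $E$ is supported on $X$, we have $E\cap vEv^{-1}=1$, and the double cosets $Ev^{\pm1}E$ are all distinct. Also $\prod_jv_j\neq1$. Call the corners $t^{-1}v^{\pm1}t$ *marked*.

In both types the stable letters are made to commute with $E_*$, and they all have the same weight. We require that **in each relator the coefficients weigh at most half as much as the stable letters.**

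A *pinch* is now a subword $t^{-\epsilon}yt^\epsilon$, with $t$ a stable letter and $\rho(y)\in E_*$. Consider two words $s_0y_1s_1\cdots y_ls_l$ and $s_0x_1s_1\cdots x_ls_l$ with the same signed stable letters $s_i$. They *match* if there are $e_0,\dots,e_l\in E_*$ with $y_i\equiv e_{i-1}^{-1}x_ie_i$ for all $i$.

No corner of a relator is a pinch. Moreover:

**(SC)** *If three consecutive corners of a relator or its inverse match three consecutive corners of another such word, then they are the same corners of the same word, and some $e_i$ is trivial.*

In type I, a corner is determined by its signs and indices, together with whether its coefficient is $1$ or $\sigma$ when the signs agree. In type II, one of the three corners is marked, and it can match only itself, with trivial $e_i$ on both sides.

Consider the group obtained from $V$ by freely adjoining all the other letters and making the stable letters commute with $E_*$. Say that $w$ has *area at most $K$* if, in this group, it is a product of conjugates of relators, of old words $y$ with $\rho(y)=1$, and of their inverses, where these words have total weight at most $K$. The conjugators are unrestricted.

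**Lemma 6.2.** *Let $\rho$ be $k$-consistent, and let $w$ have weight and area at most $k/C$, where $C$ is an absolute constant. Then $w$ is an old word with $w\equiv1$, or contains a pinch, or contains a subword matching a segment with all but at most $9$ stable letters of a relator.*

*Proof.* Take a van Kampen diagram for $w$ in which the relator cells and the cells with $\rho(y)=1$ have total weight at most $k/C$. Its other cells are relations of $V$, and commutators of stable letters with generators of $E_*$. Minimise the number of relator cells, and then the number of commutator cells.

The edges labelled by old letters have total weight at most $2k/C$. Therefore any subdiagram without stable letters has boundary label $\equiv1$: we can remove its cells one at a time, and each intermediate boundary traverses each edge at most twice.

The commutator cells form bands, whose two sides have the same label in $E_*$. No band is closed, since it could be cut out. Form a graph $\Lambda$ on the sphere, with a vertex for each relator cell, a vertex $\infty$ for the exterior, and an edge for each maximal band, possibly of length zero. Call a face *ordinary* if it is a disc not containing the base point. The word read around an ordinary face is $\equiv1$.

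There is thus no ordinary monogon at a relator cell. Suppose that three consecutive ordinary bigons lie between relator cells. By (SC) these cells are distinct mirror images, joined by a band whose label is trivial in $V$. They can then be cancelled at the cost of $V$-cells and commutator cells only, contrary to minimality. So a family of parallel edges between relator cells has at most three members.

If $\Lambda$ were disconnected, an innermost component not containing $\infty$ would have all faces but one ordinary. After merging parallel edges, its vertices would have degree at least $33$, and all faces but one would have at least three sides. This contradicts Euler's formula. So $\Lambda$ is connected.

If $\Lambda$ has no edges, then $w$ is an old word and $w\equiv1$. Otherwise the dual of $\Lambda$, with the cell at $\infty$ removed, is a disc diagram. Its cells have at least $100$ edges, and its interior arcs have at most three.

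We apply Greendlinger's lemma in the form [MW, Theorem 9.4]: a nontrivial $C(6)$ disc diagram is a single cell, or has at least two spurs or shells. A shell is a cell whose boundary consists of one outer path and at most three interior arcs. Choose a spur or shell whose outer path does not have the base point in its interior. A spur gives a pinch. A shell, or a single cell, gives the required match. ∎

Call a segment *long* if it contains at least three quarters of the stable letters of its relator and, in type II, begins and ends with a marked corner. Define $\kappa$ by Dehn's algorithm, which repeats the following steps for as long as possible:

- replace a pinch $t^{-\epsilon}yt^\epsilon$ by $\rho(y)$;
- if a subword matches a long segment $r_1$ of a cyclically permuted relator or inverse relator $r_1r_2$, replace it by $e_0^{-1}r_2^{-1}e_l$.

Return $\bot$ if a stable letter remains.

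Matches can be found effectively. In type II, the value $\rho(y_i)$ at a marked corner determines $e_{i-1}$ and $e_i$. The values at corners with coefficient $c^{\pm1}$ determine the remaining $e_i$. One then checks all the equations using $\rho$. Whether or not $\rho$ is consistent, no step increases the weight, and all queries have weight at most $C|w|$.

**Lemma 6.3.** *This reduction is good, with absolute constants.*

*Proof.* A step using a relator $r$ lowers the weight of the stable letters by at least $|r|/3$. So the relators used have total weight at most $3|w|$. The relations $\rho(y)=1$ used in a step weigh at most as much as the old letters deleted plus the relator used. Hence $w$ differs from its final word by area at most $10|w|$.

Conversely, let $y$ be an old word, and suppose that $wy^{-1}$ has weight and area at most $k/C$. Apply Lemma 6.2 to the final word times $y^{-1}$. Since no further step is possible, we get $\kappa(w)\equiv y$. Both conditions for goodness follow, because area is subadditive and invariant under conjugation. ∎

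## 7. The fixed point

### 7.1 The tower

Give $\mathbf t,\mathbf u,\mathbf h\in\Sigma$ weight $1$. Let $\rho$ be an evaluator on $\Sigma$, and let $e\ge1$. Put $\eta=1/(C_1e)$, where the integer $C_1$ is chosen below. We perform the following extensions in turn. The group notation describes what they will be once $\rho$ is known to define a group $Y$.

| Group | Construction | Weights of new letters |
|---|---|---|
| $J\times Y$ | direct product | $1$ |
| $P_0$ | $\tau^{-1}j\tau=j\varphi(j)$ for $j\in M_e$ | $1$ |
| $P$ | type II, with letter $t_P$, $g_2=\sigma$ and $\boldsymbol\delta=[\mathbf u,\mathbf h]$ | $4$ |
| $L$ | type I | $1$ |
| $B_0$ | $[u,P]=1$ | $\eta$ |
| $B_1$ | $[z,D]=1$ | $1$ |
| $B$ | type II, with letter $t_B$, $g_2=1$ and no $\boldsymbol\delta$ | $\eta$ |
| $B^+$ | $h^2=[h,Q]=1$ | $\eta$ |

In both type II steps take $n=50/\eta$, and use the same two words $w_{g_1},w_{g_2}$. The weight requirement of Section 6.2 then holds for all relators.

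Each step has a reduction. A word for $J\times Y$ has a $J$-part $j$ and a $\Sigma$-part $y$, and we return $y$ if $j=1$ in $J$, and $\bot$ otherwise. This reduction is good. The other steps use Section 6. Membership in $P$ and in $D$ is tested by the reductions already constructed. Centralising pinches do not increase weight. Two steps need further comment.

**The step $P_0$.** For a $J$-word $j$, use $(**)$ to decide by exhaustive search whether $j\in M_e$. If so, let $\varphi(j)$ be the image of the first shortest $M_e$-word for $j$. Put
$$\theta_1(jy)=j\varphi(j)\ \text{ if } j\in M_e,\ y\equiv1;\qquad \theta_{-1}(jy)=j\ \text{ if } j\in M_e,\ y\equiv\varphi(j).$$
Pinches preserve the $J$-letters. At any stage, the words $\varphi(j)$ that are present come from disjoint sets of $J$-letters. So the weight grows by at most a constant factor.

Suppose that $\rho$ is $k$-consistent and that
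$$R_e=\{w\text{ reduced}:\rho(w)=1\}.\tag{4}$$
By $(*)$, we have $\varphi(w)\equiv1$ for every word $w$ of length at most $k/C$ in $F^{(e)}$ that represents an element of $Z_e$. A trivial $M_e$-word can be reduced to the empty word, without increasing its length, by free cancellations and by moving syllables in $Z_e$ to the other factor. So $\varphi(w)\equiv1$ for all trivial $M_e$-words of length at most $k/C$. Hence $\varphi$ is multiplicative up to $\equiv$ on short words, and Lemma 6.1 applies.

**The step $B^+$.** To test membership in $Q$, reduce to a $B_0$-word $w=\ell_0u^{\epsilon_1}\ell_1\cdots u^{\epsilon_l}\ell_l$. Let $\nu(w)$ be the sum of those $\epsilon_i$ for which $\ell_0\cdots\ell_{i-1}$ passes the test for $P$. Accept if $\ell_0\cdots\ell_l$ passes that test and $\nu(w)=0$.

On short words, pinches change neither this product nor $\nu$. So $w\equiv y$ implies that the two products are equivalent and that $\nu(w)-\nu(y)=\nu(wy^{-1})=0$. Also $\nu$ is additive on words whose product lies in $P$. The test therefore defines a local subgroup.

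Now substitute $t_B,u,h$ for $\mathbf t,\mathbf u,\mathbf h$ in a $\Sigma$-word, apply all the reductions from the top of the tower down, and finally apply $\rho$. This defines a new evaluator $\Phi_e(\rho)$ on $\Sigma$.

The substitution multiplies weights by $\eta$. The constants in Section 6 and in $(**)$ do not depend on $e$ or $\eta$. So on an input of weight $n$, the queries to $\rho$ have weight at most $C\eta n$, and the queries to the word problem of $J$ have length at most $Ce\eta n$. Fix $C_1$, independently of $e$, so large that the following hold.

1. For any $\rho$, an input of weight $n$ leads only to $\rho$-queries of weight at most $n/2$. Each $J$-query takes time at most $f(n+C)$.
2. If $\rho$ is $k$-consistent, satisfies (4), and has $\rho(\boldsymbol\delta)=\bot$, then $\Phi_e(\rho)$ is $2k$-consistent.

### 7.2 Closing the loop

By property 1, recursion on weight defines, for every $e$, a unique evaluator $\rho_e$ with $\rho_e=\Phi_e(\rho_e)$. No consistency is needed for this.

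We bound its running time on a word of length $n$. The number of calls to $\rho_e$ and to $J$ made directly by one run of $\Phi_e$ is bounded by a primitive recursive function of $e$ and the weight of the input. The recursion has depth at most $n+1$, so the total number of calls is bounded by a primitive recursive function of $e$ and $n$.

The work between calls consists of word manipulations and calculations with prefix replacements in $V$. It is primitive recursive in $e$ and the current data. So $\rho_e$ is computed in time $g(e+f(n+C))$, for one increasing primitive recursive function $g$ independent of $e$.

By Kleene's recursion theorem, with padding, there are arbitrarily large $e$ such that program $e$ computes its own index, then computes $\rho_e(w)$, and accepts exactly when $\rho_e(w)=1$. After enlarging $g$, these programs obey the same time bound. For large $e$ and all $n$,
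$$g(e+f(n+C))\le\mathrm{Ack}(f(n+e-1))\le f(n+e).$$
Fix such an $e$, and put $\rho=\rho_e$. Then (4) holds.

We also have $\rho(\boldsymbol\delta)=\bot$, because $u^{-1}$ fails the test for $Q$, so that $uhu^{-1}h$ has no pinch. Every evaluator on $\Sigma$ is $\frac12$-consistent. By property 2 and induction, $\rho$ is $k$-consistent for every $k$.

So $\rho$ defines a group $Y=\langle\Sigma\mid R_e\rangle$ containing $V$, and $\varphi:M_e\to Y$ is a homomorphism. By Britton's lemma, the normal form for amalgams and Lemma 6.2, the table is now a chain of inclusions of groups, and the reductions solve their word problems.

### 7.3 Proof of Proposition 2.1

**Finite presentation.** Present $P_0$ by the relations of $J$, the commutation of the generators of $J$ with $\Sigma$, and the relations $\tau^{-1}j\tau=j\varphi(j)$ for the generators $j$ of $M_e$. The relations of $Y$ follow, as in Higman's rope trick. Indeed, for $w\in R_e$, the word $\beta^ew\alpha\tilde w^{-1}\beta^{-e}$ equals its barred copy in $J$, and conjugating both by $\tau$ gives $w=1$.

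So $P_0$ is finitely presented. Since $D$ and $E$ are finitely generated, $P$, $L$ and $B$ are finitely presented too. Also $\Gamma\le J\le P$.

**(A)** The statement about words is Lemma 6.2. Sending every $t_i$ to $1$ defines a retraction $L\to P$, because $30d+100$ is even. The first family of type I relators shows that $N=\langle t_i\rangle$ is normal. Killing $P$ and comparing the two families kills every $t_i$.

For malnormality, suppose that $xpx^{-1}\in P$ with $p\in P\setminus\{1\}$ and $x\notin P$. Replacing $x$ within $PxP$, write it with the fewest stable letters, beginning and ending with one. Then $xpx^{-1}$ has no pinch, so it contains almost all of a relator. That segment cannot contain the middle corner, whose two indices agree. So it lies in $x$ or $x^{-1}$, contradicting minimality.

Finally $t_i\notin P$, and the infinite group $P$ acts freely on $N\setminus\{1\}$. So $N$ is infinite.

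**(C)** The type II relators show that $P$ is generated by $V$ and $t_Pct_P^{-1}$, and that $B$ is generated by $V$ and $t_Bct_B^{-1}$. So the subgroup in (C) projects onto both factors. The word $w_{g_1}w_{g_2}^{-1}$ equals $1$ in $B$ and $\sigma$ in $P$, so the subgroup contains $(1,\sigma)$. Every nontrivial element of $V$ normally generates $P$. Hence the subgroup is $B\times P$.

**(B)** The group $B^+$ is generated by $V,t_B,u,h$. The equation $\rho=\Phi_e(\rho)$ says that $\mathbf t,\mathbf u,\mathbf h\mapsto t_B,u,h$ defines an isomorphism $Y\to B^+$ fixing $V$. Let $\gamma:B^+\to Y\le P$ be its inverse. Killing $\gamma([u,h])=\boldsymbol\delta$ kills the nontrivial element $\prod_jv_j$ of $V$, and hence kills $P$.

**(D)** The word in (D) has no pinch, since $c\notin E$ and the inner $y_i$ are not in $V$. None of its corners matches a marked corner, again because the inner $y_i$ are not in $V$. By Lemma 6.2 it is nontrivial.

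This proves Proposition 2.1, and completes the proofs of Theorem A and Corollary B. ∎

## References

[AG] M. Aschbacher and R. Guralnick, *Some applications of the first cohomology group*, J. Algebra 90 (1984).

[AO] G. Arzhantseva and A. Olshanskii, *The class of groups all of whose subgroups with lesser number of generators are free is generic*, Math. Notes 59 (1996).

[BDHH] C. Bleak, C. Donoven, S. Harper and J. Hyde, *Generating simple vigorous groups*, arXiv:2607.21754.

[BEH] C. Bleak, L. Elliott and J. Hyde, *Sufficient conditions for a group of homeomorphisms of the Cantor set to be two-generated*, J. Inst. Math. Jussieu (2024).

[BM] M. Burger and S. Mozes, *Groups acting on trees: from local to global structure*, Publ. Math. IHÉS 92 (2000).

[BZ] J. Belk and M. Zaremsky, *Twisted Brin–Thompson groups*, Geom. Topol. 26 (2022).

[Gu] V. Guba, *A finitely generated simple group with free 2-generated subgroups*, Siberian Math. J. 27 (1986).

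[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961).

[MW] J. McCammond and D. Wise, *Fans and ladders in small cancellation theory*, Proc. London Math. Soc. 84 (2002).

[OA] OpenAI, *Finite algebraic envelopes and the Boone–Higman conjecture*, preprint, September 2026, github.com/openai/math.

[Ol] A. Olshanskii, *Space functions of groups*, Trans. Amer. Math. Soc. 364 (2012); arXiv:1009.3580.

[OT] D. Osin and A. Thom, *Normal generation and $\ell^2$-Betti numbers of groups*, Math. Ann. 355 (2013).

[Ri] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[Sm] S. Smith, *A product for permutation groups and topological groups*, Duke Math. J. 166 (2017).

[St] J. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).

[Ti] J. Tits, *Sur le groupe des automorphismes d'un arbre*, in Essays on Topology and Related Topics, Springer, 1970.
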